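\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\sB}{{\mathcal B}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\J}{{\mathbb J}}
\newcommand{\BP}{{\mathbb P}}
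\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ker}{Ker}

\title[Finite determinacy of germs of minimal rational curves]{Boundedness and finite determinacy of germs of minimal rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a projective manifold be chain-connected by a family of minimal rational curves whose variety of minimal rational tangents (VMRT) at a general point is irreducible. We prove that this VMRT, whatever projective variety it is, determines the germ of a general minimal rational curve up to finitely many parameters. More precisely, once the dimension of the manifold and the degree of the VMRT are fixed, the families of germs are classified by points of a Chow variety and are determined by infinitesimal neighborhoods of a fixed order. Moreover, the quotients of these manifolds by their local symmetries are birationally bounded. No homogeneity, smoothness or isotriviality of the VMRT is assumed, and the manifold need not be Fano. The proof rests on a general fact: tensors of bounded degree along a very free rational curve of bounded anticanonical degree have only finitely many local moduli. To apply it, we show that the VMRT varies with bounded degree along a minimal rational curve.
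\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theory of varieties of minimal rational tangents (VMRT), due to Hwang and Mok, studies a uniruled projective manifold $X$ through the variety $\sC_x\subset\BP T_xX$ of directions of minimal rational curves at a general point $x$ (see the surveys \cite{Hw14}, \cite{Hw26}). The link between this infinitesimal object and $X$ is the germ of $X$ along a minimal rational curve. This leads to the problem posed as Question 1.1 of \cite{HL21}.

\begin{question}\label{q.1}
How much of the germ of $X$ along a general minimal rational curve can be recovered from the projective variety $\sC_x\subset \BP T_xX$ at one general point?
\end{question}

For Fano manifolds of Picard number 1 with irreducible VMRT, the germ determines the manifold, by the Cartan--Fubini type extension theorem of \cite{HM01} (stated in this form as Theorem 1.2 of \cite{HL21}).

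The known answers to Question \ref{q.1} concern particular varieties $\sC_x$. If it is the VMRT of a homogeneous space $G/P$ associated with a long root, there is only one germ, by Mok \cite{Mo} and Hong--Hwang \cite{HH08}. For symplectic and odd-symplectic Grassmannians uniqueness fails, and Hwang and Li found a finite list in its place.

\begin{theorem}[\cite{HL21}]\label{t.HL}
If $\sC_x$ is projectively equivalent to the VMRT of a symplectic or an odd-symplectic Grassmannian, then the germ of a general minimal rational curve is that of a general line on some presymplectic Grassmannian.
\end{theorem}

Other special VMRT, such as complete intersections and homogeneous varieties, are studied in \cite{FH}, \cite{HL22} and \cite{Liu}. In general one cannot expect a finite list: hyperplane sections of Grassmannians give continuous families of germs with the same VMRT (Example \ref{e.section}).

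So what can be true for an arbitrary VMRT? A field of subvarieties of $\BP TX$ depends on arbitrary functions, and the manifolds in Question \ref{q.1} do not form a bounded family. Our main result is that only finitely many parameters survive. We use the following terms to state it.

\begin{definition}\label{d.type}
Let $\sK$ be a family of minimal rational curves on a projective manifold $X$ of dimension $n\geq 2$.
\begin{itemize}
\item[(1)] The family is {\em connecting} if two general points of $X$ are joined by a chain of free members of $\sK$. This holds, for instance, if $X$ has Picard number 1 or if $\sC_x$ spans $\BP T_xX$.
\item[(2)] The pair $(X,\sK)$ is {\em of type} $(n,d)$ if $\sK$ is connecting and its VMRT at a general point is irreducible of degree at most $d$.
\item[(3)] Two pairs $(X,\sK)$ and $(X',\sK')$ are {\em germ-equivalent} if some unbendable members of $\sK$ and $\sK'$ have biholomorphic germs (see Subsection \ref{ss.basic}). The same then holds for all corresponding small deformations of these members, so they can be taken general.
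\end{itemize}
\end{definition}

\begin{theorem}\label{t.bounded}
Given $n$ and $d$, there are an affine space $\J$ and an integer $D$ with the following property. Each pair $(X,\sK)$ of type $(n,d)$ has a naturally associated irreducible algebraic subvariety $\Sigma(X,\sK)\subset\J$ of degree at most $D$, and two pairs are germ-equivalent if and only if their subvarieties are equal.
\end{theorem}

Thus the germ-equivalence classes with any prescribed irreducible VMRT are distinguished by points of a Chow variety of finite type. The VMRT may be singular or linearly degenerate, and its moduli may vary with $x$. The hypothesis that $\sK$ is connecting cannot be dropped (Example \ref{e.cubic}).

The parameters can be read off at a fixed finite order.

\begin{theorem}\label{t.finite}
Given $n$ and $d$, there is an integer $k$ such that two pairs $(X,\sK)$ and $(X',\sK')$ of type $(n,d)$ are germ-equivalent in each of the following cases.
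\begin{itemize}
\item[(a)] A general member of $\sK$ and a general member of $\sK'$ have isomorphic $k$-th infinitesimal neighborhoods.
\item[(b)] The VMRT have generically finite Gauss maps (e.g., they are nonsingular and not linear), and the two VMRT-structures agree to order $k$ at a general point of $X$ and a general point of $X'$.
\end{itemize}
\end{theorem}

Here `general' refers to Zariski open sets attached to each pair separately, and agreement to order $k$ is explained in Definition \ref{d.tensor}. Hwang \cite{Hw19} proved that the full formal neighborhood of a general free rational curve determines its germ (see also \cite{HH24}). The point of Theorem \ref{t.finite} is that one finite order serves for all pairs of type $(n,d)$.

There is also a global consequence. By an {\em infinitesimal automorphism} of $\sK$, we mean a holomorphic vector field on an open subset of $X$ whose flow sends germs of general members of $\sK$ to germs of members of $\sK$.

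\begin{theorem}\label{t.birational}
Given $n$ and $d$, there is an integer $D'$ such that each pair $(X,\sK)$ of type $(n,d)$ admits a dominant rational map $\pi:X\dashrightarrow B$ with irreducible general fiber, satisfying the following.
\begin{itemize}
\item[(1)] $B$ is a projective variety of degree at most $D'$, and the image of a general member of $\sK$ has degree at most $D'$.
\item[(2)] On a dense open subset of $X$, the tangent spaces to the fibers of $\pi$ are spanned by infinitesimal automorphisms of $\sK$.
\end{itemize}
In particular, the manifolds $X$ for which $\sK$ has no nonzero infinitesimal automorphism are birationally bounded.
\end{theorem}

The last statement applies whenever the projective equivalence class of $\sC_x$ depends on $n$ parameters.

These results are qualitative. They do not list the germs with a given VMRT, and we make no attempt to obtain good constants. For Fano manifolds, finite-dimensionality already follows from the boundedness theorem of \cite{KMM}. What is new is that it holds for arbitrary projective manifolds, the setting of Question \ref{q.1} and Theorem \ref{t.HL}, with the degree of the VMRT replacing the ampleness of $-K_X$.

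Why is a different method needed? The proofs in \cite{Mo}, \cite{HH08} and \cite{HL21} have two steps.
\begin{itemize}
\item[(I)] The VMRT does not degenerate along a general minimal rational curve.
\item[(II)] The resulting geometric structure has a Cartan connection, whose curvature vanishes because of the rational curves.
\end{itemize}
Neither step is available for an arbitrary VMRT, and we replace each by an estimate. In place of (I), we show that the VMRT varies along a minimal rational curve $C$ with degree bounded in terms of $n$ and $d$. The reason is that an irreducible variety of bounded degree is determined by a jet of bounded order at one point, and the jets of the VMRT at the tangent directions of $C$ lie in vector bundles controlled by $TX|_C$. In place of (II), we consider all algebraic relations among the Taylor coefficients of the structure. The rational curves bound the degrees of these relations, and a uniform prolongation theorem bounds the order needed.

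The variety defined by these relations is an algebraic form of Cartan's classifying manifold (\cite{Ol}). We call it the signature, as in \cite{KRV} for plane curves; compare also \cite{Du}. Our zero estimate adapts the multiplicity argument of \cite{Na}, \cite{Ca} and \cite{KMM}.

\medskip
Section \ref{s.tensor} treats general tensors and does not involve minimal rational curves. In Section \ref{s.family} we encode $\sK$ by a tensor and bound its degree. Section \ref{s.germ} compares this tensor with the germs of the curves. Section \ref{s.examples} contains three examples, and the theorems are deduced in Section \ref{s.proof}.

\bigskip
\noindent{\bf Conventions}

\noindent 1. The ground field is $\C$ and varieties are irreducible. Open sets are Euclidean unless called Zariski open.

\noindent 2. $\BP V$ is the space of lines in $V$. The degree of an affine variety is that of its projective closure.

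\noindent 3. We use two standard facts about an affine variety $Z$ of degree at most $e$. It is the zero set of polynomials of degree at most $e$. By B\'ezout's theorem, a polynomial of degree at most $m$ whose restriction to $Z$ has order greater than $me$ at a nonsingular point vanishes on $Z$.

\section{Tensors of bounded degree along a rational curve}\label{s.tensor}

\subsection{Statement of the main result on signatures}

\begin{notation}\label{n.jets}
Let $X$ be a complex manifold of dimension $n$, and let $J_2X$ be the bundle of 2-jets of maps $(\C,0)\to X$. A chart $z=(z_1,\dots,z_n)$ gives coordinates $\dot z_i,\ddot z_i$ on its fibers, which have weights 1 and 2. Let $E_m$ be the vector bundle on $X$ of polynomials of weight $m$ on these fibers. It contains $\Sym^mT^*X$ and has a filtration with quotients
$$\Sym^aT^*X\otimes\Sym^bT^*X,\qquad a+2b=m.$$
In this section we fix $n$, $m\geq1$ and $r$ with $1\leq r\leq {\rm rank}\,E_m$. Put $\sE=\wedge^rE_m$ and $N={\rm rank}\,\sE$. Wedge products of monomials in $\dot z_i,\ddot z_i$ give a local basis $\theta_1(z),\dots,\theta_N(z)$ of $\sE$.
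\end{notation}

\begin{definition}\label{d.bounded}
A {\em tensor} on a projective manifold $X$ is a nonzero section $\tau\in H^0(X,\sE\otimes A)$ for some line bundle $A$.
\begin{itemize}
\item[(1)] A map $f:\BP^1\to X$ is a {\em $b$-curve} if $f^*TX$ is ample, $\deg f^*TX\leq b$ and $\deg f^*A\leq b$. The tensor is {\em $b$-bounded} if a $b$-curve exists. We write $X^o$ for the union of all $b$-curves.
\item[(2)] Two tensors are {\em locally equivalent} if they correspond to each other under a biholomorphism of nonempty open subsets and an isomorphism of the line bundles over them.
\item[(3)] A {\em symmetry} of $\tau$ is a local holomorphic vector field $Y$ such that ${\rm Lie}_Y\tau$ is a holomorphic multiple of $\tau$ in a local trivialization of $A$.
\end{itemize}
\end{definition}

A $b$-curve satisfies $H^1(\BP^1,f^*TX(-2))=0$. Hence $X^o$ is Zariski open, and for each $x\in X^o$ the points $f(1)$ of the $b$-curves with $f(0)=x$ are Zariski dense in $X$.

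\begin{definition}\label{d.signature}
A {\em frame} at $x\in X$ is a pair $(z,\lambda)$ of a chart $z$ centered at $x$ and a local generator $\lambda$ of $A^{-1}$. Writing $\lambda\tau=\sum_a\varphi^a(z)\theta_a(z)$, we obtain the {\em coefficient map} $\varphi:(\C^n,0)\to\C^N$.

Let $\J_l$ be the vector space of $l$-jets of maps $(\C^n,0)\to\C^N$. Let $P_l\to X$ be the bundle of jets of frames, of order $l+2$ in $z$ and order $l$ in $\lambda$. It is a principal bundle under a connected linear algebraic group $G_l$, which acts linearly on $\J_l$ by change of frame. The $l$-jet of $\varphi$ defines an equivariant morphism
$$\sigma_l:P_l\to\J_l.$$
The Zariski closure $\Sigma_l(\tau)\subset\J_l$ of its image is the $l$-th {\em signature} of $\tau$.
\end{definition}

The space $\J_l$ and the group $G_l$ do not depend on $X$ or $\tau$.

\begin{theorem}\label{t.tensor}
There is an integer $j=j(n,m,r)$, and for each $b$ there are integers $D,k_0,D'$ depending only on $n,m,r,b$, such that the following holds for all $b$-bounded tensors $\tau$ on $X$ and $\tau'$ on $X'$.
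\begin{itemize}
\item[(1)] $\deg\Sigma_j(\tau)\leq D$.
\item[(2)] If the coefficient maps in some frames at $x\in X^o$ and $x'\in X'^o$ have the same $k_0$-jet, then $\Sigma_j(\tau)=\Sigma_j(\tau')$.
\item[(3)] $\tau$ and $\tau'$ are locally equivalent if and only if $\Sigma_j(\tau)=\Sigma_j(\tau')$.
\item[(4)] There is a dominant rational map $\pi:X\dashrightarrow B$ with irreducible general fiber onto a projective variety of degree at most $D'$. It has degree at most $D'$ on a general deformation of any $b$-curve. On a dense open subset of $X$, the tangent spaces to its fibers are spanned by symmetries of $\tau$.
\end{itemize}
\end{theorem}

The proof occupies the rest of the section. The integer $j$ is chosen in Lemma \ref{l.Janet}; the next subsection is valid for any $j$.

\subsection{A zero estimate}

Put
$$M=\dim\J_j,\qquad c=(j+2)b+1,\qquad \delta=Mc(j+rm).$$

\begin{lemma}\label{l.lift}
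Let $f$ be a $b$-curve and let $e_0,e_1\in P_j$ lie over $f(0),f(1)$. Then $f$ has a rational lift $s:\BP^1\dashrightarrow P_j$ with $s(0)=e_0$ and $s(1)=e_1$ such that
$$\sigma_j\circ s=(a_1/a_0,\dots,a_M/a_0)$$
for polynomials $a_i$ of degree at most $\delta$.
\end{lemma}

\begin{proof}
Write $J^l(\cdot)$ for the bundle of $l$-jets of sections on $X$. Let ${\mathfrak m}\subset f^*J^{j+2}(\sO_X)$ be the bundle of jets of functions with value zero. It has a filtration with quotients $\Sym^if^*T^*X$ for $1\leq i\leq j+2$. Likewise $f^*J^j(A^{-1})$ has a filtration with quotients $\Sym^if^*T^*X\otimes f^*A^{-1}$ for $0\leq i\leq j$.

The summands of $f^*T^*X$ have degrees between $-b$ and $0$. So all summands of these quotients have degree at least $1-c$, and both bundles have vanishing $H^1$ after twisting by $\sO(c-2)$. We can therefore find sections
$$z_1,\dots,z_n\in H^0(\BP^1,{\mathfrak m}(c\cdot\infty)),\qquad \lambda\in H^0(\BP^1,f^*J^j(A^{-1})(c\cdot\infty))$$
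whose values at $0$ and $1$ are $e_0$ and $e_1$. They define $s$.

Let $\sB=f^*J^j(\sE)$, a bundle of rank $M$ and of nonpositive degree. For $|\alpha|\leq j$, the $j$-jet of $z^\alpha\theta_a(z)$ is obtained by applying a multilinear bundle map to at most $j+rm$ of the sections $z_i$. So it is a section of $\sB(c(j+rm)\cdot\infty)$, and so is the $j$-jet of $\lambda\tau$. The jets of the $z^\alpha\theta_a(z)$ form a basis of $\sB$ at a general point, and the components of $\sigma_j\circ s$ are the coordinates of $\lambda\tau$ in this basis. By Cramer's rule, they are quotients with a common denominator of sections of $\det\sB\otimes\sO(\delta)$. This line bundle has degree at most $\delta$.
\end{proof}

\begin{lemma}\label{l.zero}
Let $F$ be a polynomial of degree at most $l$ on $\J_j$. If $F\circ\sigma_j$ has order greater than $l\delta$ at a point $e_0\in P_j$ over $X^o$, then $F$ vanishes on $\Sigma_j(\tau)$.
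\end{lemma}

\begin{proof}
For $s$ as in Lemma \ref{l.lift}, the function $F\circ\sigma_j\circ s$ has a numerator of degree at most $l\delta$ and a zero of greater order at $0$. Thus it is zero, and $F(\sigma_j(e_1))=0$. The points $e_1$ obtained in this way are Zariski dense in $P_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.tensor} (1) and (2)]
Let $q=\dim\Sigma_j(\tau)$. Choose $e_0$ over $X^o$ such that $\sigma_j(e_0)$ is a nonsingular point of $\Sigma_j(\tau)$. By Lemma \ref{l.zero}, the restriction to $\Sigma_j(\tau)$ of a polynomial of degree at most $l$ is determined by its $l\delta$-jet at this point. These restrictions therefore form a space of dimension at most $\binom{l\delta+q}{q}$. Letting $l\to\infty$ gives $\deg\Sigma_j(\tau)\leq\delta^q$. This proves (1) with $D=\delta^M$.

For (2), put $k_0=j+D\delta$. The given frames identify $P_j$ over a neighborhood of $x$, and the corresponding bundle over a neighborhood of $x'$, with the product of $G_j$ and a neighborhood of $0\in\C^n$. Under this identification, $\sigma_j-\sigma'_j$ has order greater than $k_0-j=D\delta$ at the points over $0$. Let $F$ be a polynomial of degree at most $D$ vanishing on $\Sigma_j(\tau')$. Then $F\circ\sigma_j'=0$, so $F$ vanishes on $\Sigma_j(\tau)$ by Lemma \ref{l.zero}. Since such polynomials cut out $\Sigma_j(\tau')$, we have $\Sigma_j(\tau)\subset\Sigma_j(\tau')$. The other inclusion follows by symmetry.
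\end{proof}

\subsection{A uniform bound for prolongations}

Let $\F$ be a field of characteristic zero with commuting derivations $\partial_1,\dots,\partial_n$, and let $\sD=\F[\partial_1,\dots,\partial_n]$ be its ring of linear differential operators. Let $L$ be an $N\times(n+1)$ matrix over $\sD$ with entries of order at most 2. Set
$$S_l=\{Q\in\sD^N:\ QL=0,\ {\rm ord}\,Q\leq l\}.$$
The use of Dickson's lemma to get bounds independent of the coefficients is a known device in differential algebra; see e.g. \cite{Pi}.

\begin{lemma}\label{l.Janet}
There is an integer $j$ depending only on $n$ and $N$ such that
\begin{itemize}
\item[(i)] $S_{l+1}=S_l+\sum_i\F\cdot\partial_iS_l$ for all $l\geq j$; and
\item[(ii)] each element of order zero in $\sD^NL$ equals $QL$ for some $Q$ of order at most $j$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the left submodule $\{(QL,Q)\}$ of $\sD^{n+1}\oplus\sD^N$. It has $N$ generators of order at most 2. Order the monomials $\partial^\alpha {\bf e}_i$ so that those of the first summand exceed those of the second, and within each summand by $|\alpha|$, then lexicographically by $\alpha$, then by $i$. We compute a Gr\"obner basis by Buchberger's algorithm, which is valid over $\sD$ (Chapter 4 of \cite{KLMP}). At each step we form the $S$-pair of two elements already found, reduce its leading term as long as possible, and adjoin the remainder if it is nonzero.

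Suppose that all elements found so far have order at most $e$. Then the $S$-pair has order at most $2e$. While its first component is nonzero, the order of that component does not increase under reduction. So each reduction subtracts a scalar multiple of $\partial^\gamma g$ with $|\gamma|\leq2e$ and ${\rm ord}\,g\leq e$. Once the first component is zero, only elements with zero first component are used, and the order does not increase. Thus the remainder has order at most $3e$.

It follows that the leading monomial of the $i$-th adjoined element has order at most $2\cdot3^i$. It is not divisible by any earlier leading monomial. The finite sequences of monomials with these two properties form a finitely branching tree depending only on $n$ and $N$. It has no infinite branch by Dickson's lemma, so it is finite by K\"onig's lemma. Hence we get a Gr\"obner basis whose elements have order at most some $j=j(n,N)$.

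The basis elements with zero first component form a Gr\"obner basis of $\bigcup_lS_l$ for an ordering that refines the order of operators. Division by them gives (i). The first components of the other elements form a Gr\"obner basis of $\sD^NL$. An element of order zero is an $\F$-linear combination of those of order zero, which gives (ii).
\end{proof}

\subsection{The signature determines the tensor}\label{ss.equivalence}

Fix a chart $z$ and a generator $\lambda$ of $A^{-1}$ on a connected open set $U\subset X$, with coefficient map $\varphi:U\to\C^N$. Let $\F$ be the field of meromorphic functions on $U$. For a vector field $Y$ and a function $h$, let $L(Y,h)$ be the coefficient vector of
$${\rm Lie}_Y(\lambda\tau)+h\lambda\tau.$$
Then $L$ is a matrix as in the previous subsection, and we take $j$ from Lemma \ref{l.Janet}.

For $u\in U$, let $e_u\in P_l$ be the jet of the frame $(z-z(u),\lambda)$. A tangent vector to $P_l$ at $e_u$ is a pair consisting of an $(l+2)$-jet of $Y$ and an $l$-jet of $h$ at $u$, and
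\begin{equation}\label{e.dsigma}
{\rm d}\sigma_l(Y,h)=\mbox{the $l$-jet of $L(Y,h)$ at $u$}.
\end{equation}
By equivariance, for general $u\in U$ the map $\sigma_l$ has its maximal rank at $e_u$, and $\sigma_l(e_u)$ is a nonsingular point of $\Sigma_l=\Sigma_l(\tau)$. For such $u$ sufficiently general, the annihilator of the image of (\ref{e.dsigma}) is the specialization of $S_l$ at $u$. Therefore
\begin{equation}\label{e.codim}
\dim\J_l-\dim\Sigma_l=\dim_\F S_l.
\end{equation}

\begin{proposition}\label{p.prolong}
If $\Sigma_j(\tau)=\Sigma_j(\tau')$, then $\Sigma_l(\tau)=\Sigma_l(\tau')$ for all $l$.
\end{proposition}

\begin{proof}
As $\Sigma_{l+1}$ dominates $\Sigma_l$, it suffices to recover $\Sigma_{l+1}$ from $\Sigma_l$ for $l\geq j$. View a polynomial $F$ on $\J_l$ as a polynomial in the derivatives $\varphi^a_\alpha$, $|\alpha|\leq l$, and let $D_iF$ be its total derivatives. Let $V\subset\J_{l+1}$ be the zero set of all $F$ and $D_iF$, with $F$ in the ideal of $\Sigma_l$. It depends only on $\Sigma_l$. Such an $F$ vanishes on the jets of a coefficient map at all points of its domain, so $\Sigma_{l+1}\subset V$.

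For $F$ in this ideal, the row vector $Q_F$ with entries
$$\sum_{|\alpha|\leq l}\frac{\partial F}{\partial\varphi^a_\alpha}(\sigma_l(e_u))\,\partial^\alpha,\qquad 1\leq a\leq N,$$
belongs to $S_l$ by (\ref{e.dsigma}). The $Q_F$ span $S_l$ over $\F$, by (\ref{e.codim}) and the nonsingularity of $\Sigma_l$ at $\sigma_l(e_u)$.

The equations $D_iF=0$ are affine linear in the derivatives of order $l+1$. Over $\sigma_l(e_u)$, their linear parts are the terms of order $l+1$ of the operators $\partial_iQ_F$. By Lemma \ref{l.Janet} (i), these have rank $t=\dim_\F S_{l+1}/S_l$ for general $u$. So a general fiber of $V\to\Sigma_l$ is an affine subspace of codimension at least $t$ in a fiber of $\J_{l+1}\to\J_l$. It contains the fiber of $\Sigma_{l+1}\to\Sigma_l$, which has codimension exactly $t$ by (\ref{e.codim}). Hence $\Sigma_{l+1}$ is the unique component of $V$ dominating $\Sigma_l$.
\end{proof}

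To obtain holomorphic maps we use Ritt's theorem of zeroes (Theorem 2 of \cite{PPR}).

\begin{theorem}[Ritt]\label{t.Ritt}
Let $K$ be a field of meromorphic functions on a domain $W\subset\C^n$, stable under $\partial_1,\dots,\partial_n$. Any nonzero, differentially finitely generated differential $K$-algebra admits a differential $K$-algebra homomorphism to the field of meromorphic functions on some subdomain of $W$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t.tensor} (3)]
Locally equivalent tensors have equal signatures, because the part of $P_j$ over any nonempty open set is Zariski dense.

Conversely, assume that $\Sigma_j(\tau)=\Sigma_j(\tau')$. Choose an affine Zariski open set $X_0\subset X$ with \'etale coordinates and a generator $\lambda$ of $A^{-1}$. Let $R$ be the coordinate ring of the scheme of pairs $(g,h)$, where $g:(\C^n,0)\to X_0$ is a formal map with nonzero Jacobian and $h$ is an invertible formal function. This is a differential domain. It is differentially generated by the coordinates of $g$, by $h$, and by the inverses of $h$ and of the Jacobian.

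The coefficients of $h\cdot g^*(\lambda\tau)$ define a differential homomorphism to $R$ from the ring of differential polynomials in $\varphi^1,\dots,\varphi^N$. Its kernel is the union of the ideals of the $\Sigma_l(\tau)$. Construct $R'$ from $\tau'$ in the same way. By Proposition \ref{p.prolong}, the two kernels agree. So $R$ and $R'$ contain a common differential subring $R_0$, generated by the $\varphi^a$.

The ring $R\otimes_{R_0}R'$ is nonzero, as one sees by tensoring with the fraction field of $R_0$. Apply Theorem \ref{t.Ritt} to it with $K=\C$, and shrink the domain so that the images of the generators are holomorphic. We obtain local biholomorphisms $g:W\to X$ and $g':W\to X'$, and nowhere vanishing functions $h,h'$, such that
$$h\cdot g^*(\lambda\tau)=h'\cdot g'^*(\lambda'\tau').$$
Then $g'\circ g^{-1}$ is a local equivalence on a small open set.
\end{proof}

\subsection{The quotient by symmetries}

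\begin{proof}[Proof of Theorem \ref{t.tensor} (4)]
The degrees of the closures of $G_j$-orbits in $\J_j$ are bounded by an integer $l$ depending only on this representation. For $x\in X$ and $e\in P_j$ over $x$, let $\psi(x)$ be the space of polynomials of degree at most $l$ vanishing on $G_j\cdot\sigma_j(e)$. It determines this orbit, and $x\mapsto\psi(x)$ is a rational map from $X$ to a Grassmannian.

The space $\psi(x)$ is the kernel of the linear map sending $F$ to the function $g\mapsto F(g\cdot\sigma_j(e))$ on $G_j$. The matrix entries of this linear map are polynomials of degree at most $l$ in $\sigma_j(e)$, and the Pl\"ucker coordinates of the kernel are minors of this matrix. So by Lemma \ref{l.lift}, if $f$ is a $b$-curve through a general point, then
$$\deg(\psi\circ f)\leq\delta_1:=l\delta\binom{M+l}{l}.$$

Let $\widehat B$ be a nonsingular projective model of the algebraic closure of $\C(\psi(X))$ in $\C(X)$, chosen with a morphism to the Grassmannian. Let $H$ be the pull-back of the Pl\"ucker line bundle. If $\widehat B$ is not a point, then $H$ is big and globally generated, so $|K_{\widehat B}+(2n+1)H|$ maps $\widehat B$ birationally onto a projective variety $B$ (see Section 5.1 of \cite{La}). A general deformation of a $b$-curve maps to a member of a covering family of rational curves on $\widehat B$, on which $K_{\widehat B}$ has negative degree. So its degree in $B$ is at most $\delta_2=(2n+1)\delta_1$. Such curves join a general point of $B$ to a Zariski dense set of points. Counting jets as in the proof of (1) gives $\deg B\leq D':=\delta_2^n$. If $\widehat B$ is a point, we take $B=\widehat B$.

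It remains to describe the fibers of $\pi:X\dashrightarrow B$. Let $q$ be their dimension, and use the notation of Subsection \ref{ss.equivalence} on an arbitrarily small $U$. By generic smoothness and (\ref{e.dsigma}), the tangent space to the fiber at a general $u\in U$ consists of the values $Y(u)$ of those jets $(Y,h)$ for which $L(Y,h)$ has zero $j$-jet at $u$. Its annihilator is given by the operators $QL$ with ${\rm ord}\,Q\leq j$ which have order zero and do not involve $h$. By Lemma \ref{l.Janet} (ii), the restriction on ${\rm ord}\,Q$ can be removed.

Thus the classes of the unknowns $Y_1,\dots,Y_n$ span an $\F$-subspace of dimension $q$ in $\sQ=\sD^{n+1}/\sD^NL$. Say $Y_1,\dots,Y_q$ are independent. Apply Theorem \ref{t.Ritt} with $K=\F$ to the algebra obtained from $\Sym_\F(\sQ^{\oplus q})$ by inverting the determinant of the $q$ copies of $(Y_1,\dots,Y_q)$. This gives $q$ pointwise independent symmetries on a subdomain of $U$. They are tangent to the fibers, so they span their tangent spaces.
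\end{proof}

\section{The tensors of a family of minimal rational curves}\label{s.family}

\subsection{Basic properties of minimal rational curves}\label{ss.basic}

A {\em family of minimal rational curves} on a projective manifold $X$ is an irreducible component $\sK$ of the normalized space of rational curves, with universal $\BP^1$-bundle $\rho:\sU\to\sK$ and evaluation $\mu:\sU\to X$, such that $\sK_x=\mu^{-1}(x)$ is nonempty and projective for general $x$. We use the following standard facts.
\begin{itemize}
\item[(K1)] The morphism $\mu$ is smooth along free members, and all members through a general point are free. A general member avoids any given subset of codimension at least 2. It is {\em unbendable}: its normalization $f:\BP^1\to X$ is an immersion with
$$f^*TX\cong\sO(2)\oplus\sO(1)^p\oplus\sO^{n-1-p},\qquad p=\dim\sK_x.$$
See II.3 and IV.2.9 of \cite{Ko}.
\item[(K2)] For general $x$, the members through $x$ are immersed at $x$. Their tangent directions define a finite birational morphism from $\sK_x$ onto the VMRT $\sC_x\subset\BP T_xX$. See Theorems 3.3 and 3.4 of \cite{Ke} and Theorem 1 of \cite{HM04}.
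\end{itemize}
The closure $\sC\subset\BP TX$ of the union of the general $\sC_x$ is the {\em VMRT-structure}.

The normalization $f$ of an unbendable member $C$ extends to a local biholomorphism $X_C\to X$ from a complex manifold $X_C$ containing $\BP^1$ as a submanifold. By the {\em germ} and the {\em infinitesimal neighborhoods} of $C$ we mean those of $\BP^1\subset X_C$. If $C$ is nonsingular, they are the usual ones.

From now on, $(X,\sK)$ is a pair of type $(n,d)$. Then $\sK_x$ is irreducible for general $x$ by (K2).

\begin{lemma}\label{l.chain}
We have $p\geq1$. Moreover, there is a map $f:\BP^1\to X$ such that $f^*TX$ is ample and $f_*\BP^1$ is numerically equivalent to $nC$, for $C$ a member of $\sK$.
\end{lemma}

\begin{proof}
Let $\sU^o\subset\sU$ be the union of the free members. If $p=0$, then $\sU^o\to X$ is \'etale and birational, hence injective. Distinct free members are then disjoint, which is impossible since $\sK$ is connecting and $n\geq2$.

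Let $W_1=\sU^o\times_{\sK}\sU^o$, and let $W_l=W_1\times_X\cdots\times_XW_1$ be the space of chains of $l$ free members with two marked end points. Both maps $W_1\to X$ are smooth with irreducible general fiber, so each $W_l$ is irreducible. The closures $R_l\subset X\times X$ of the sets of end points form an increasing sequence of varieties containing the diagonal. Since $R_{l+1}$ is the closure of the image of $R_l\times_XW_1$, the sequence is constant once two consecutive terms agree. As $\sK$ is connecting, we get $R_n=X\times X$.

A chain of free rational curves can be smoothed (II.7.6 of \cite{Ko}). So the pairs $(f(0),f(1))$, for maps $f$ of class $nC$, are dense in $X\times X$. These maps form finitely many irreducible families, one of which dominates $X\times X$. For its general member, $f^*TX$ is ample by generic smoothness.
\end{proof}

\subsection{The variety of 2-jets}

We use 2-jets of the curves, in addition to their tangents, so as to need no condition on the Gauss map.

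\begin{notation}
For general $x$, let $\sS_x\subset(J_2X)_x\cong\C^{2n}$ be the closure of the set of 2-jets at $0$ of the normalizations $f$ of members of $\sK$ with $f(0)=x$. It is irreducible of dimension $p+2<2n$ and is stable under the weighted action of $\C^*$.

Let $\omega$ be the relative cotangent bundle of $\rho$. Let $\sF_w$ be the vector bundle on $\sU$ of polynomials of weight $w$ on 2-jets of curves in the fibers of $\rho$. It has a filtration with quotients $\omega^{a+b}$, $a+2b=w$, and there is a restriction homomorphism $\mu^*E_w\to\sF_w$.
\end{notation}

\begin{lemma}\label{l.degree}
$\deg\sS_x\leq d_1:=2^nn(n+1)d$.
\end{lemma}

\begin{proof}
By (K2), the line bundle $\omega|_{\sK_x}$ is the pull-back of $\sO(1)$ from $\sC_x$. It is ample and globally generated, with top self-intersection at most $d$. The restrictions to $\sS_x$ of polynomials of weight $w$ inject into $H^0(\sK_x,\sF_w)$. A polynomial of degree at most $l$ involves only weights $w\leq2l$, and there are $(l+1)^2$ pairs $(a,b)$ with $a+2b\leq2l$. So the restrictions of such polynomials form a space of dimension at most
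$$(l+1)^2\,h^0(\sK_x,\omega^{2l})\leq\frac{2^pd}{p!}\,l^{p+2}+O(l^{p+1}).$$
Hence $\deg\sS_x\leq2^p(p+1)(p+2)d\leq d_1$.
\end{proof}

\begin{definition}\label{d.tensor}
Put $m=2d_1$ and $\kappa=md_1$. Let $\sI\subset E_m$ be the saturated subsheaf whose general fiber $\sI_x$ consists of the polynomials of weight $m$ vanishing on $\sS_x$. Let $\sI^\flat=\sI\cap\Sym^mT^*X$. Its general fiber consists of the forms of degree $m$ vanishing on $\sC_x$.

For $r={\rm rank}\,\sI$ and $A=(\det\sI)^{-1}$, the inclusion $\sI\subset E_m$ gives a tensor
$$\tau_{\sK}\in H^0(X,\wedge^rE_m\otimes A).$$
If $\sC_x\neq\BP T_xX$, then $\sI^\flat$ gives a tensor $\tau_\sC$ in the same way.

Two VMRT-structures {\em agree to order} $k$ at general points $x$ and $x'$ if, in suitable charts centered at these points, the two maps $z\mapsto\sI^\flat_z$ to the Grassmannian of subspaces of $\Sym^m(\C^n)^*$ have the same $k$-jet at $0$.
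\end{definition}

The variety $\sS_x$ is the zero set of weighted homogeneous polynomials of weight at most $2d_1$. Multiplying these by monomials in the $\dot z_i$, we see that $\sI_x$ cuts out $\sS_x$ on $\{\dot z\neq0\}$. Thus $r\geq1$, and the line spanned by $\tau_\sK(x)$ determines $\sS_x$. Similarly $\tau_\sC(x)$ determines $\sC_x$.

\begin{lemma}\label{l.jet}
There is a dense Zariski open set $\sU^1\subset\sU$ with the following property. Let $u\in\sU^1$ and $x=\mu(u)$, and let $f$ be any parametrization of the corresponding member with $u$ as the origin. Let $F\in(E_m)_x$, viewed as a function on the space of deformations of $f$ fixing $f(0)=x$. If $F$ has order greater than $\kappa$ at $f$, then $F\in\sI_x$.
\end{lemma}

\begin{proof}
For general $u$, the map from this space of deformations to $\sS_x$ is a submersion at $f$ onto a neighborhood of a nonsingular point. This condition is invariant under reparametrizations fixing the origin, so it depends only on $u$. When it holds, $F|_{\sS_x}$ has order greater than $md_1$ at a nonsingular point. Since $F$ has degree at most $m$, it vanishes on $\sS_x$.
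\end{proof}

\subsection{The degree along a minimal rational curve}

The next proposition is our replacement for step (I) of the introduction.

\begin{proposition}\label{p.key}
The tensors $\tau_\sK$ and $\tau_\sC$ are $b$-bounded for an integer $b$ depending only on $n$ and $d$.
\end{proposition}

\begin{proof}
On the locus where $\mu$ is smooth, let $\sJ$ be the bundle of $\kappa$-jets of sections of $\sF_m$ along the fibers of $\mu$. Since $\mu^*E_m$ is canonically trivial along these fibers, the restriction $\mu^*E_m\to\sF_m$ prolongs to a homomorphism of vector bundles
$$\beta:\mu^*E_m\to\sJ.$$
By Lemma \ref{l.jet}, its kernel at $u\in\sU^1$ is $\sI_{\mu(u)}$.

Let $C$ be a general member of $\sK$. Identify the corresponding fiber of $\rho$ with $\BP^1$, so that $\mu$ restricts to the normalization $f$. This fiber meets $\sU^1$, and $\sI$ is a subbundle along $C$ by (K1). Hence $\beta$ induces an injection of sheaves
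$$f^*(E_m/\sI)\hookrightarrow\sJ|_{\BP^1}.$$

The normal bundle of $f$ is $N_f=\sO(1)^p\oplus\sO^{n-1-p}$. The relative tangent bundle of $\mu$ restricts on $\BP^1$ to
$$\Ker\big(H^0(N_f)\otimes\sO\to N_f\big)\cong\sO(-1)^p,$$
and $\omega$ restricts to $\sO(-2)$. Thus $\sJ|_{\BP^1}$ has a filtration by line bundles of degree at most $\kappa$. Any subsheaf of rank $s$ then has degree at most $s\kappa$. Also $f^*E_m$ has a filtration by line bundles of degree at least $-2m$. With $R={\rm rank}\,E_m$, we conclude that
$$A\cdot C=\deg f^*(E_m/\sI)-\deg f^*E_m\leq R(\kappa+2m).$$
The same argument applies to $\sI^\flat\subset\Sym^mT^*X$. Finally, $-K_X\cdot C=p+2\leq n+1$. So the curve of Lemma \ref{l.chain} is a $b$-curve for
$$b=n\cdot\max\{n+1,\ R(\kappa+2m)\}.$$
\end{proof}

\section{Tensors and germs}\label{s.germ}

Throughout this section, $(X,\sK)$ and $(X',\sK')$ are pairs of type $(n,d)$. The extension along a curve in the next proof follows an idea of \cite{HM01}.

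\begin{proposition}\label{p.germ}
The pairs are germ-equivalent if and only if $\sI$ and $\sI'$ have the same rank and $\tau_\sK,\tau_{\sK'}$ are locally equivalent. If the VMRT have generically finite Gauss maps, then local equivalence of $\tau_\sC$ and $\tau_{\sC'}$ also implies germ-equivalence.
\end{proposition}

\begin{proof}
A biholomorphism of germs of unbendable members matches their small deformations. So it matches open pieces of $\sS_x$ and $\sS'_{x'}$, for corresponding general points $x$ and $x'$ of some open sets. These varieties are irreducible, so it matches $\sI$ with $\sI'$ and gives a local equivalence.

Conversely, let $g$ be a local equivalence of $\tau_\sK$ and $\tau_{\sK'}$. It sends $\sS_x$ to $\sS'_{g(x)}$, and hence $\sC_x$ to $\sC'_{g(x)}$. By (K2), the varieties $\sU$ and $\sC$ are birational over $X$. So ${\rm d}g$ induces a biholomorphism $\widehat g$ between small open subsets of $\sU$ and $\sU'$, consisting of general points, which preserves $\Ker{\rm d}\mu$.

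The fiber of $\sS_x$ over a general tangent vector in the cone of $\sC_x$ consists of the 2-jets of the unique member tangent to it. The 2-jet of a curve determines the tangent line of its lift to $\BP TX$. Therefore $\widehat g$ also preserves $\Ker{\rm d}\rho$.

Under the hypothesis on the Gauss maps, the same conclusion holds for a local equivalence of $\tau_\sC$ and $\tau_{\sC'}$. Indeed, $\Ker{\rm d}\rho$ is then the Cauchy characteristic of a distribution determined by $\sC\subset\BP TX$ alone (Propositions 4 and 8 of \cite{HM04}).

In both cases $\widehat g$ descends, after shrinking, to a biholomorphism $\bar g:O\to O'$ between connected open sets of unbendable members of $\sK$ and $\sK'$. Consider
$$\iota:\rho^{-1}(O)\to\Gr(p,TO),\qquad u\mapsto{\rm d}\rho(\Ker{\rm d}_u\mu).$$
On a fiber of $\rho$, this sends $y\in\BP^1$ to $H^0(N_f(-y))\subset H^0(N_f)$. It is an embedding of $\BP^1$ because $p\geq1$. So $\iota$ is a closed embedding of a connected manifold, and so is the corresponding map $\iota'$.

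We have ${\rm d}\bar g\circ\iota=\iota'\circ\widehat g$ on the domain of $\widehat g$. By the identity theorem, ${\rm d}\bar g$ maps the image of $\iota$ onto that of $\iota'$. Hence $\widehat g$ extends to a biholomorphism $\rho^{-1}(O)\to\rho'^{-1}(O')$, which still preserves $\Ker{\rm d}\mu$.

Let $C$ be a member in $O$ and let $C'$ be its image under $\bar g$. Near the fiber of $\rho$ over $C$, the map $\mu$ lifts to a submersion to $X_C$ which maps that fiber isomorphically onto $\BP^1$. The same holds for $C'$. So $\widehat g$ descends near each point of the fiber to a local biholomorphism from $X_C$ to $X'_{C'}$. These glue along $\BP^1$ to a biholomorphism of germs.
\end{proof}

\begin{proposition}\label{p.neighborhood}
Let $C$ and $C'$ be general members of $\sK$ and $\sK'$. Suppose that their infinitesimal neighborhoods of order $k=k_0+\kappa+2$ are isomorphic. Then $\sI$ and $\sI'$ have the same rank, and there are frames at points of $X^o$ and $X'^o$ in which the coefficient maps of $\tau_\sK$ and $\tau_{\sK'}$ have the same $k_0$-jet.
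\end{proposition}

\begin{proof}
Choose parametrizations $f$ and $f'$ that correspond under the isomorphism. We take the origin general, so that it gives points of $\sU^1$ and $\sU'^1$ over points $x\in X^o$ and $x'\in X'^o$ at which $\sI$ and $\sI'$ are subbundles.

Let $H$ and $H'$ be the nonsingular germs of the deformation spaces of the maps $f$ and $f'$. A deformation over a local Artin algebra whose maximal ideal has zero $(k+1)$-th power factors through the $k$-th infinitesimal neighborhood of the curve. So the $k$-th infinitesimal neighborhoods of $f\in H$ and $f'\in H'$ are isomorphic, compatibly with evaluation. Extend this isomorphism to an identification $H=H'$, and choose charts at $x$ and $x'$ that correspond to order $k$. The two evaluation maps $H\times(\C,0)\to\C^n$ then have the same $k$-jet.

Evaluation at $0$ is a submersion. Complete it to coordinates $(z,w)$ on $H$, using the same functions $w$ for $X$ and for $X'$. In the respective coordinates, let $\gamma(z,w)$ and $\gamma'(z,w)\in\C^{2n}$ be the 2-jets of the curves at $0$. Then $\gamma$ and $\gamma'$ have the same $(k-2)$-jet at the origin.

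For a polynomial $F$ of weight $m$, let $\Lambda(z)F$ be the $\kappa$-jet at $w=0$ of $F(\gamma(z,w))$, and define $\Lambda'(z)$ similarly. The matrices $\Lambda$ and $\Lambda'$ have the same $k_0$-jet at $z=0$. By Lemma \ref{l.jet}, their kernels near $0$ are $\sI_z$ and $\sI'_z$. In particular, both matrices have constant rank. It follows that the kernels have the same dimension, and have the same $k_0$-jet as maps to the Grassmannian. It remains to choose generators of $A^{-1}$ and $A'^{-1}$ that make the same nonzero Pl\"ucker coordinate identically equal to 1.
\end{proof}

\section{Examples}\label{s.examples}

\begin{example}\label{e.section}
Continuous parameters do occur for a fixed VMRT. Let $X$ be a nonsingular hyperplane section of $G=\Gr(3,\C^s)$ with $s\geq9$, and let $\sK$ be its family of lines. The VMRT at a general point is a nonsingular hyperplane section of the Segre variety $\BP^2\times\BP^{s-4}$. It is given by a matrix of rank 3, so its projective equivalence class does not depend on $X$.

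The bundle $TG(-1)$ has no cohomology by Bott's theorem, and $H^i(X,TX)=0$ for $i\geq2$ because $X$ is Fano. Hence
$$h^1(X,TX)-h^0(X,TX)=\binom s3-s^2>0,$$
and these manifolds have continuous moduli. By \cite{HM01}, non-isomorphic ones are not germ-equivalent.
\end{example}

\begin{example}\label{e.cubic}
The family must be connecting. Let $X$ be a projective fivefold fibered over a curve in cubic fourfolds, and let $\sK$ be the family of lines in the fibers. The VMRT is an irreducible curve of degree 6. A germ-equivalence preserves the fibration, since the VMRT spans the tangent spaces to the fibers. By \cite{HM01}, corresponding fibers are isomorphic. So the curve traced out in the moduli space of cubic fourfolds is an invariant of the germ. This can be any algebraic curve in that space.
\end{example}

\begin{example}\label{e.quadric}
In Theorem \ref{t.birational} (1), the map $\pi$ cannot always be taken birational. Let $\C^*$ act on a quadric $Q^n\subset\BP^{n+1}$, $n\geq3$, with distinct weights. For a large prime $q$, its subgroup of order $q$ acts freely outside a finite set. Let $X_q$ be a resolution of the quotient which is an isomorphism over the nonsingular locus. The lines through a general point avoid the finite set, so their images make $X_q$ into a pair of type $(n,2)$.

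A rational function on $X_q$ of degree at most $e$ on a general member pulls back to $F/F'$, where $F$ and $F'$ are coprime forms of degree at most $e$ on $Q^n$. They are eigenvectors of the subgroup of order $q$ with the same character. If $q$ is large compared with $e$, they are eigenvectors of $\C^*$ with the same weight. Such functions cannot generate the function field of $X_q$.
\end{example}

\section{Proof of Theorems \ref{t.bounded}, \ref{t.finite} and \ref{t.birational}}\label{s.proof}

Fix $n$ and $d$. They determine $m$ and $\kappa$ by Definition \ref{d.tensor}, and $b$ by Proposition \ref{p.key}. The ranks $r$ of $\sI$ and $\sI^\flat$ are at most ${\rm rank}\,E_m$, so only finitely many values occur. For each of them, Theorem \ref{t.tensor} gives an order $j$ and a space $\J_j$. Embed these finitely many spaces as disjoint affine subspaces of one affine space $\J$. Let $D,k_0,D'$ be the largest of the corresponding constants.

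\begin{proof}[Proof of Theorem \ref{t.bounded}]
Define $\Sigma(X,\sK)=\Sigma_j(\tau_\sK)\subset\J$. Its degree is at most $D$ by Proposition \ref{p.key} and Theorem \ref{t.tensor} (1). By Theorem \ref{t.tensor} (3), two pairs give the same subvariety if and only if $\sI$ and $\sI'$ have the same rank and their tensors are locally equivalent. By Proposition \ref{p.germ}, this means that the pairs are germ-equivalent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.finite}]
Put $k=k_0+\kappa+2$. In case (a), Proposition \ref{p.neighborhood} shows that $\tau_\sK$ and $\tau_{\sK'}$ satisfy the hypothesis of Theorem \ref{t.tensor} (2). In case (b), the VMRT are not linear because $p\geq1$, so $\tau_\sC$ and $\tau_{\sC'}$ are defined. They satisfy the same hypothesis once a Pl\"ucker coordinate is normalized to 1. In both cases, Theorem \ref{t.tensor} (2) and (3) give a local equivalence of the tensors, and Proposition \ref{p.germ} gives a germ-equivalence.
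\end{proof}

\begin{proof}[Proof of Theorem \ref{t.birational}]
Apply Theorem \ref{t.tensor} (4) to $\tau_\sK$. A general member $C$ of $\sK$ and a general deformation of the curve of Lemma \ref{l.chain} both avoid the indeterminacy locus of $\pi$. The latter curve has class $nC$, so the bound on its degree gives one for $\pi(C)$. This proves (1).

The flow of a symmetry of $\tau_\sK$ consists of local equivalences. By the proof of Proposition \ref{p.germ}, they send germs of general members to germs of members. This proves (2).

If $\sK$ has no nonzero infinitesimal automorphism, the general fiber of $\pi$ is irreducible of dimension zero. Then $X$ is birational to a variety of dimension $n$ and degree at most $D'$.
\end{proof}

\end{document}
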